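\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\| #1\right\|}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[On Pohozaev's nonexistence theorem]{On Pohozaev's nonexistence theorem and positive solutions of finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for $n\geq 3$ and $p>5$ the equation $-\Delta u=u^p$ has positive solutions in $H^1_0\cap L^{p+1}$ of a ball of $\RR^n$. Thus in dimension three Pohozaev's nonexistence theorem fails for positive solutions in the energy class at every supercritical exponent. In that dimension we also find the exact Lebesgue exponent at which nonexistence is restored. As a consequence of the construction, we obtain positive entire solutions of finite energy.
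\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq3$, $p>1$, and let $B$ be the unit ball of $\RR^n$. We consider the problem
\begin{equation}\label{LE}
-\Delta u=u^p,\quad u>0 \quad\text{in } B,\qquad u=0\quad\text{on }\partial B.
\end{equation}
By a \emph{finite energy solution} we mean a positive function $u\in H^1_0(B)\cap L^{p+1}(B)$ that satisfies the equation in the sense of distributions. These are the positive critical points of
$$\int_B \Big(\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1}\Big)dx$$
on its natural domain. For a smooth vector field $Y$ with compact support we set
\begin{equation*}
\mathcal{S}_u(Y):=\int \Big[\nabla u\cdot DY\,\nabla u-\Big(\frac12|\nabla u|^2-\frac{u^{p+1}}{p+1}\Big){\rm div}\,Y\Big]dx.
\end{equation*}
A solution is called \emph{stationary} if $\mathcal{S}_u=0$. Every $C^2$ solution is stationary.

A classical theorem of Pohozaev \cite{Po} says that \eqref{LE} has no solution in $C^2(\overline B)$ when $p\geq\frac{n+2}{n-2}$. At the critical exponent, finite energy solutions are classical by a theorem of Brezis and Kato \cite{BK}, and so they are excluded as well. Above the critical exponent there is no such regularity theorem, and Pacard's partial regularity theorem \cite{Pa1} takes stationarity as a hypothesis. This leaves the question of whether Pohozaev's theorem holds in the energy class.

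Singular distributional solutions of \eqref{LE} were constructed by Pacard \cite{Pa2}, Chen and Lin \cite{CL}, and Mazzeo and Pacard \cite{MP}; see \cite{DMP} for boundary singularities. The work closest to ours is \cite{MP}, which produces solutions that are singular along a submanifold of codimension $N\geq 3$ when $\frac{N}{N-2}<p<\frac{N+2}{N-2}$. This includes supercritical exponents. However, it requires $p<5$, and the solutions have infinite energy. For harmonic maps, finite energy solutions that are far from stationary were found by Rivi\`ere \cite{Ri}. We have not found in the literature a finite energy solution of \eqref{LE} for any supercritical exponent.

Our main purpose is to answer the question in the negative, for all supercritical exponents when $n=3$. We write $x=(y,z)\in\RR^{n-2}\times\RR^2$ and $\Sigma_r=\{(y,0):|y|\leq r\}$.

\begin{theorem}\label{Main}
Let $n\geq3$ and $p>5$. Then \eqref{LE} has uncountably many finite energy solutions which belong to $C^2(\overline B\setminus\Sigma_{1/2})$ and satisfy
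$$u(x)\leq C(n,p)\,{\rm dist}(x,\Sigma_{1/2})^{-\frac{2}{p-1}}.$$
\end{theorem}

These solutions are not stationary, since otherwise Pohozaev's identity would apply to them.

The proof is topological. We add a source concentrated at a scale $\eps$, and we average the nonlinearity over a length $\eps$ in the outward radial direction only. The averaged problem is not variational, but it satisfies a Pohozaev identity with a favorable sign. Hence it has no positive solution without the source, and a degree argument forces the solutions with the source to reach a size independent of $\eps$. The source disappears as $\eps\to0$, and the main estimate shows that the energy stays bounded.

Several tools in this scheme are known. The bound for the mass comes from test functions, as in Baras and Pierre \cite{BP}. The energy on the cylinder goes back to Fowler; see \cite{BV} for nonradial solutions. The reflections are those of \cite{GNN}, and the fixed point index is used as in \cite{Am, FLN}. The idea of feeding a Pohozaev identity with Sobolev inequalities on well chosen slices is due to Serrin and Zou \cite{SZ} and Souplet \cite{So}.

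In dimension three, our solutions lie in every Lebesgue space that Pohozaev's theorem permits.

\begin{theorem}\label{Sharp}
Let $n=3$, $p>5$, and $q\geq p+1$. Then \eqref{LE} has a finite energy solution in $L^q(B)$ if and only if $q<\frac{3(p-1)}{2}$. Moreover, the solutions constructed for Theorem \ref{Main} belong to $L^q(B)$ for all such $q$, and they are smooth in $B$ outside a countable compact set.
\end{theorem}

Our estimates do not depend on the radius of the ball. This leads to the following result in the whole space, where Pohozaev's identity likewise excludes classical solutions of finite energy.

\begin{theorem}\label{Entire}
Let $n\geq3$ and $p>5$. There is a positive distributional solution of $-\Delta u=u^p$ in $\RR^n$ such that $u\in L^{p+1}(\RR^n)$, $\nabla u\in L^2(\RR^n)$, and $u(x)\simeq|x|^{2-n}$ for $|x|\geq2$.
\end{theorem}

Finally, we point out that our method does not cover the range $\frac{n+2}{n-2}<p\leq5$, which is nonempty when $n\geq4$; see Remark \ref{Five}.

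\vspace{.2in}
\noindent {\bf Notation.} From now on $p>5$, and
\begin{gather*}
\alpha=\frac{2}{p-1},\qquad a=n-2-2\alpha,\qquad b=\alpha(n-2-\alpha),\\
\tau=\frac1{2(p+1)},\qquad \ell=1+\frac{\tau}{p}.
\end{gather*}
Thus $2\alpha<1$, $a>0$, $b>0$, $\alpha p=2+\alpha$, and $3/\ell>2+\alpha$. We write $F\lesssim G$ if $F\leq CG$, and $F\simeq G$ if also $G\lesssim F$. Unless stated otherwise, constants depend only on $n$ and $p$.

\section{Proof of Theorem \ref{Main}}

Let $S$ be the unit sphere of $\RR^n$, and let $\langle\cdot,\cdot\rangle$ and $\norm{\cdot}_2$ be the inner product and the norm of $L^2(S)$. For $x=e^t\omega$ with $\omega\in S$, put $u(x)=e^{-\alpha t}v(t,\omega)$. Then $-\Delta u=u^p$ becomes $Lv=v^p$, where
$$L=-\partial_t^2-a\partial_t+A,\qquad A=-\Delta_S+b.$$
In this section all functions on $\RR\times S$ depend only on $t$ and on $\theta=\arcsin(|z|/|x|)\in[0,\pi/2]$. For such functions
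$$\Delta_S v=v_{\theta\theta}+(\cot\theta-(n-3)\tan\theta)v_\theta .$$

For $\theta\leq1$ we also view them as functions of $\xi=(t,\zeta)\in\RR\times\RR^2$, where $|\zeta|=\theta$. In these three variables, $L$ equals $-\Delta_\xi$ plus lower order terms with smooth coefficients independent of $t$, and the surface measure becomes $c_n(1+O(|\zeta|^2))d\zeta$. We set
$$Q_r(t_0)=\{|t-t_0|<r,\ \theta<r\}.$$

We now describe the approximate problem. Let $T\geq2$, $0<\eps<1/10$, and $\beta=\alpha/2$. Let $\mathcal X$ be the Banach space of continuous functions $v(t,\theta)$ that vanish for $t\geq T$ and satisfy $\norm{v}_{\mathcal X}:=\sup e^{-\beta t}|v|<\infty$. Let $\mathcal C$ be the closed convex cone of all nonnegative $v\in\mathcal X$ that are nonincreasing in $\theta$ and satisfy
\begin{equation}\label{refl}
e^{at_1/2}v(t_1,\theta)\geq e^{at_2/2}v(t_2,\theta)\qquad\text{whenever } |t_1|\leq t_2 .
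\end{equation}
In particular, the functions in $\mathcal C$ are nonincreasing in $t$ for $t\geq0$.

Fix an even function $\chi\in C_c^\infty(-1,1)$ that is nonincreasing on $[0,\infty)$ and equal to $1$ on $[0,1/2]$. Our source is
$$f(t,\theta)=e^{-at/2}\chi(t/\eps)\chi(\theta/\eps)\in\mathcal C.$$
For $g\in\mathcal X$, let $Gg$ be the bounded solution of $Lv=g$ in $\{t<T\}$ that vanishes at $t=T$, extended by zero. Let
$$Kg(t,\theta)=\frac1\eps\int_0^\infty e^{-s/\eps}g(t+s,\theta)\,ds,$$
so that $(1-\eps\partial_t)Kg=g$. We shall solve
\begin{equation}\label{fix}
v=\mathcal T(\lambda,v):=GK(v^p+\lambda f),\qquad v\in\mathcal C,\quad\lambda\geq0 .
\end{equation}
We need five lemmas.

\begin{lemma}\label{Cone}
The operator $GK$ is bounded on $\mathcal X$, and $\mathcal T$ is a continuous compact map of $[0,\infty)\times\mathcal C$ into $\mathcal C$.
\end{lemma}

\begin{proof}
The cone is preserved by $v\mapsto v^p$, since $e^{-a(p-1)t/2}$ is decreasing. It is preserved by $K$, since $|t_1|\leq t_2$ implies $|t_1+s|\leq t_2+s$ for $s\geq0$.

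Let $g\in\mathcal C$ and $v=Gg$. Then $v\geq0$. To check monotonicity in $\theta$ we may assume, by approximation, that $g$ is smooth with bounded derivatives. The function $v_\theta$ is then bounded, vanishes for $\theta\in\{0,\pi/2\}$ and for $t=T$, and satisfies
$$\Big(L+\frac1{\sin^2\theta}+\frac{n-3}{\cos^2\theta}\Big)v_\theta=g_\theta\leq0.$$
Hence $v_\theta\leq0$ by the maximum principle. Next, $w=e^{at/2}v$ satisfies
$$(-\partial_t^2+A+a^2/4)w=e^{at/2}g.$$
For $0\leq s<T$, the function $w(2s-t,\theta)-w(t,\theta)$ is a supersolution of this operator in $\{s<t<T\}$, by \eqref{refl} for $g$. It is nonnegative at $t=s$ and at $t=T$, and hence in between. This gives \eqref{refl} for $v$.

For $0<\gamma<\alpha$ we have $Le^{\gamma t}=(b-a\gamma-\gamma^2)e^{\gamma t}$ with a positive coefficient, and $Ke^{\gamma t}=(1-\eps\gamma)^{-1}e^{\gamma t}$. Taking $\gamma=\beta$ shows that $GK$ is bounded and that $\mathcal T$ is continuous. Taking $\gamma=3\alpha/4\in(\beta,p\beta)$ shows that $\mathcal T$ maps a bounded set to functions bounded by a fixed multiple of $e^{\gamma t}$. These functions are equicontinuous by elliptic estimates, so $\mathcal T$ is compact.
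\end{proof}

By Schauder estimates, a solution of \eqref{fix} lies in $C^{3,1/2}(\{t\leq T\})$, with a norm controlled by $\eps$, $\lambda$ and $\sup v$. It satisfies
\begin{equation}\label{third}
(1-\eps\partial_t)Lv=v^p+\lambda f\qquad (t<T).
\end{equation}
We write $g=K(v^p+\lambda f)\in\mathcal C$, so that $Lv=g$. We stress that the constants in the next two lemmas do not depend on $\eps$ or $T$.

\begin{lemma}\label{Point}
Let $\rho(t)=\max\{\eps,\min\{t/3,1/6\}\}$. Every solution of \eqref{fix} satisfies $\lambda\lesssim\eps^{-2-\alpha}$ and
\begin{equation}\label{pt}
|\nabla^jv(t,\theta)|\lesssim(\theta+\rho(t))^{-\alpha-j},\qquad j=0,1,2,\quad t<T.
\end{equation}
Moreover, for $t_0\in\RR$ and $\eps\leq r\leq1/2$,
\begin{equation}\label{mass}
\int_{Q_r(t_0)}\big(v^p+\lambda f+g+r^{-2}v\big)\,d\xi\lesssim r^{1-\alpha}.
\end{equation}
\end{lemma}

\begin{proof}
By monotonicity in $t$, it suffices to prove \eqref{mass} for $t_0\leq1$. Let $\psi=\chi(\frac{t-t_0}{2r})\chi(\frac{\theta}{2r})$ and $k=3p/(p-1)$. Testing \eqref{third} and $Lv=g$ with $\psi^k$, and using $\eps\leq r$, we get
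$$\int(v^p+\lambda f+g)\psi^k\lesssim r^{-2}\int v\psi^{k-3}\lesssim r^{1-3/p}\Big(\int v^p\psi^k\Big)^{1/p}.$$
This yields \eqref{mass}. The case $t_0=0$, $r=\eps$ gives the bound for $\lambda$.

As $v\geq0$, the inequality $Lv\leq g$ holds weakly across $t=T$. In the variables $\xi$, the Green function of $L$ in $Q_r(t)$ is at most $C|\xi-\xi'|^{-1}$. We subtract the Green potential of $g$ from $v$ and apply the local maximum principle (see \cite{GT}) together with \eqref{mass}. For $\eps\leq r\leq 1/2$ and $\xi=(t,\zeta)$ with $|\zeta|\leq r/2$, this gives
\begin{equation}\label{pot}
v(\xi)\lesssim r^{-\alpha}+\int_{Q_r(t)}\frac{g(\xi')}{|\xi-\xi'|}\,d\xi' .
\end{equation}
The mean of $\zeta'\mapsto|\zeta-\zeta'|^{-1}$ over any disc centered at $0$ is at most $C/|\zeta|$. Since $g$ is nonincreasing in $\theta$, it follows that for $\theta\leq r/2$,
\begin{equation}\label{pot2}
v(t,\theta)\lesssim r^{-\alpha}+\int_{t-r}^{t+r}\frac{1}{|t-t'|+\theta}\int_{|\zeta'|<r}g(t',\zeta')\,d\zeta'\,dt' .
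\end{equation}
With $r=2\theta$ and \eqref{mass}, we obtain $v\lesssim\theta^{-\alpha}$ for $\eps/2\leq\theta\leq1/4$. By monotonicity this holds for all $\theta\geq\eps/2$.

Now let $r=\rho(t)$, $|t'-t|<r$, and $t-2r<t''<t-r$. Then $g(t',\cdot)\leq e^3g(t'',\cdot)$. Indeed, if $r=\eps$ this holds because $e^{-t/\eps}g$ is nonincreasing in $t$, and if $r>\eps$ it holds because $0<t''<t'$. Averaging in $t''$ and using \eqref{mass}, we see that the inner integral in \eqref{pot2} is at most $Cr^{-\alpha}$. Hence $v(t,\theta)\lesssim r^{-\alpha}\log(2r/\theta)$ for $\theta\leq r/2$.

Together, the two bounds give $v\lesssim[\theta(\theta+\rho(t))]^{-\alpha/2}$. Also $\lambda f\lesssim(\theta+\rho(t))^{-2-\alpha}$. The function $\rho$ is nondecreasing, and $K$ averages over larger values of $t$. Therefore
$$g\lesssim[\theta(\theta+\rho(t))]^{-1-\alpha/2}.$$
We insert this into \eqref{pot} with $r=\rho(t)$. Since $\rho\simeq r$ on $Q_r(t)$ and $1+\alpha/2<2$, we get $v(t,\theta)\lesssim r^{-\alpha}$. This proves \eqref{pt} for $j=0$.

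It follows that $g\lesssim(\theta+\rho)^{-2-\alpha}$, and scaled interior and boundary gradient estimates give \eqref{pt} for $j=1$. Then
$$|\nabla g|\leq K|\nabla(v^p+\lambda f)|\lesssim(\theta+\rho)^{-3-\alpha},$$
and Schauder estimates give the case $j=2$.
\end{proof}

The bound \eqref{pt} does not control the energy, because $|\zeta|^{-2-2\alpha}$ is not integrable near $0\in\RR^2$. To go further, we define
\begin{align*}
H_0[v](t)&=\frac12\langle Av,v\rangle-\frac12\norm{v_t}_2^2-\frac1{p+1}\int_Sv^{p+1},\\
H(t)&=H_0[v](t)+\eps\langle v_{tt},v_t\rangle+\frac{\eps a}{2}\norm{v_t}_2^2 .
\end{align*}
Multiplying \eqref{third} by $v_t$ and integrating over $S$, we find
\begin{equation}\label{Hprime}
H'=a\norm{v_t}_2^2+\eps\norm{v_{tt}}_2^2+\eps\langle Av_t,v_t\rangle+\lambda\langle f,v_t\rangle .
\end{equation}
Since $v\to0$ as $t\to-\infty$ and $v$ is bounded in $C^3$, we have $H(-\infty)=0$. Thus $H$ is nonnegative and nondecreasing on $(-\infty,-\eps]$.

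\begin{lemma}\label{Energy}
Let $t_0\leq-4\eps$ and $d=\frac14\min\{|t_0|,1\}$. Every solution of \eqref{fix} satisfies
$$H(t_0)\lesssim d^{-2\alpha}\qquad\text{and}\qquad\int_{t_0-d}^{t_0+d}\int_Sv^{p+1}\lesssim d^{1-2\alpha}.$$
\end{lemma}

\begin{proof}
Put $\delta=\eps/d\leq1$ and $w(s,\zeta)=d^\alpha v(t_0+ds,d|\zeta|)$ for $|s|\leq2$, $|\zeta|\leq2$. The source vanishes in this region. Hence
\begin{equation}\label{weq}
(1-\delta\partial_s)\mathcal Lw=w^p,\qquad|\nabla^jw|\lesssim(\delta+|\zeta|)^{-\alpha-j}\quad(j\leq2),
\end{equation}
and $\int w^p\lesssim1$ by \eqref{mass}. Here $\mathcal L$ is $-\Delta$ in $\RR^3$ plus lower order terms, whose coefficients are uniformly bounded and independent of $s$. Let $D$ be the unit disc of $\RR^2$, and set
$$I_1(s)=\int_Dw_s^2\,d\zeta,\qquad I_2(s)=\int_D|\nabla_\zeta w|^2d\zeta,\qquad I_3(s)=\int_Dw^{p+1}d\zeta .$$

Let $h(s)=c_n^{-1}d^{2\alpha}H(t_0+ds)$. By \eqref{pt} and $2\alpha<1$, each of the following contributes $O(1)$ to $h$: the region $\theta>d$, the terms with $bv^2$ and $\eps av_t^2$, and the error $O(\theta^2)$ in the surface measure. Thus
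\begin{equation}\label{hform}
2h=I_2-I_1-\frac2{p+1}I_3+\delta I_1'+O(1).
\end{equation}
The function $h$ is nonnegative and nondecreasing, and \eqref{Hprime} gives
\begin{equation}\label{diss}
\delta\int_{-r}^r\int_D|\nabla w_s|^2\lesssim h(r),\qquad 1\leq r\leq2 .
\end{equation}

Set $\Phi(r)=1+h(r)+\int_{-r}^rI_3\,ds$. We must show that $\Phi(1)\lesssim1$. Let $1\leq r<r'\leq2$.

\smallskip
\emph{Step 1: a bound for $h$.} For $s<r'$ we have
\begin{equation}\label{tail}
\mathcal Lw(s,\cdot)=\frac1\delta\int_s^{r'}e^{(s-s')/\delta}w^p(s',\cdot)\,ds'+e^{(s-r')/\delta}\mathcal Lw(r',\cdot).
\end{equation}
Let $U=\{|s|<r',\ |\zeta|<2\}$. By \eqref{weq}, the norm in $L^\ell(U)$ of the last term is at most $C\delta^{3/\ell-2-\alpha}\leq C$. The norm of the first term is at most $\norm{w^p}_{L^\ell(U)}$, and by H\"older's inequality
\begin{equation}\label{holder}
\int_Uw^{p\ell}\leq\Big(\int_Uw^p\Big)^{1-\tau}\Big(\int_Uw^{p+1}\Big)^\tau .
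\end{equation}
The right side is at most $C\Phi(r')^\tau$. With $r''=(r+r')/2$, the interior $W^{2,\ell}$ estimate now gives
$$\norm{w}_{W^{2,\ell}((-r'',r'')\times D)}\lesssim(r'-r)^{-2}\Phi(r')^\tau .$$
Recall that $W^{1,\ell}(D)\subset L^2(D)$. By Fubini's theorem and \eqref{diss}, there is $s\in(r,r'')$ at which
$$I_1+I_2\lesssim(r'-r)^{-6}\Phi(r')^{2\tau},\qquad\delta\int_Dw_{ss}^2\,d\zeta\lesssim(r'-r)^{-1}\Phi(r').$$
We have $|I_1'|\leq2I_1^{1/2}(\int_Dw_{ss}^2)^{1/2}$ and $\tau<1/4$. Hence \eqref{hform} yields
\begin{equation}\label{step1}
h(r)\leq h(s)\lesssim(r'-r)^{-6}\Phi(r')^{3/4}.
\end{equation}

\smallskip
\emph{Step 2: a bound for $I_3$.} Choose $\varphi\in C_c^\infty(-r',r')$ with $0\leq\varphi\leq1$, $\varphi=1$ on $[-r,r]$, and $|\varphi'|\lesssim(r'-r)^{-1}$. We test the equation in \eqref{weq} with
$$\psi=\varphi(s)\chi(|\zeta|)Zw,\qquad Zw=2\zeta\cdot\nabla_\zeta w+w .$$
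Let $\mathcal E$ stand for any quantity bounded in absolute value by $C(r'-r)^{-1}(1+h(r'))$.

We have $|\psi|+|\nabla\psi|\lesssim(r'-r)^{-1}(\delta+|\zeta|)^{-1-\alpha}$ and
\begin{equation}\label{smalld}
\delta\int_D(\delta+|\zeta|)^{-2-2\alpha}d\zeta\lesssim\delta^{1-2\alpha}\leq1 .
\end{equation}
Thus one integration by parts, the Cauchy--Schwarz inequality, and \eqref{diss} show that $\delta\int(\mathcal Lw_s)\psi=\mathcal E$.

Next, $(w+|\nabla w|)|Zw|\lesssim|\zeta|^{-1-2\alpha}$, which is integrable over $D$. So the lower order terms of $\mathcal L$, and the term containing $\varphi'$, are of type $\mathcal E$. So is every term supported in $\{|\zeta|\geq1/2\}$. For the remaining terms we use
\begin{align*}
\nabla w\cdot\nabla Zw&=\zeta\cdot\nabla_\zeta|\nabla w|^2+2|\nabla_\zeta w|^2+|\nabla w|^2,\\
w^pZw&=\frac2{p+1}\,\zeta\cdot\nabla_\zeta w^{p+1}+w^{p+1},
\end{align*}
and integrate by parts in $\zeta\in\RR^2$. The result is
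$$\int\varphi\,(I_2-I_1)\,ds=\Big(1-\frac4{p+1}\Big)\int\varphi I_3\,ds+\mathcal E .$$
Also $\delta\int\varphi I_1'=-\delta\int\varphi'I_1=\mathcal E$ by \eqref{smalld}. Integrating \eqref{hform} against $\varphi$, we conclude that
\begin{equation}\label{step2}
\frac{p-5}{p+1}\int\varphi I_3\,ds=2\int\varphi h\,ds+\mathcal E\lesssim\frac{1+h(r')}{r'-r}.
\end{equation}

\smallskip
We apply \eqref{step2} to the pair $(r,r'')$ and \eqref{step1} to the pair $(r'',r')$. This gives
\begin{equation}\label{iter}
\Phi(r)\lesssim(r'-r)^{-7}\Phi(r')^{3/4}.
\end{equation}
Since $\Phi(2)<\infty$, iteration along $r_j=2-2^{-j}$ yields
$$\Phi(1)\leq\prod_{j\geq0}(C2^{7j})^{(3/4)^j}\lesssim1,$$
as required.
\end{proof}

\begin{lemma}\label{Limit}
Let $v_j$ solve \eqref{fix} with parameters $\eps_j\to0$, $\lambda_j\geq 0$, $T_j\geq2$, and let $H_j$ be the associated functions. Then a subsequence converges in $C^1_{\rm loc}(\{t<0,\ \theta>0\})$ to a function $v$, and for a.e. $t<0$,
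$$\norm{\partial_tv_j(t)}_2\to\norm{v_t(t)}_2,\qquad H_j(t)\to H_0[v](t).$$
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{pt}. By Lemma \ref{Energy} the sequence is bounded in $L^{p+1}_{\rm loc}(\{t<0\})$. Since $p\ell<p+1$, it follows that $v_j^p\to v^p$ in $L^\ell_{\rm loc}$.

We use \eqref{tail} with $t_0$ and $d$ fixed, so that $\delta\to0$. The first term there is an approximate identity applied to $w^p$, and the second tends to $0$ in $L^\ell$. Hence $Lv_j\to v^p$ in $L^\ell_{\rm loc}$ near $\{\theta=0,\ t<0\}$. So $v_j\to v$ in $W^{2,\ell}_{\rm loc}$ there, in the variables $\xi$.

In two dimensions, $W^{1,\ell}\subset L^2$ and $W^{2,\ell}\subset L^\infty$ locally. Thus, along a subsequence and for a.e. $t<0$, we have $v_j(t)\to v(t)$ in $H^1(S)\cap L^\infty(S)$ and $\partial_tv_j(t)\to v_t(t)$ in $L^2(S)$. Finally, $\eps_j\norm{\partial_t^2v_j}_2^2$ is bounded in $L^1_{\rm loc}(-\infty,0)$ by \eqref{Hprime} and Lemma \ref{Energy}. Hence $\eps_j\norm{\partial_t^2v_j(t)}_2\to0$ a.e. along a further subsequence, and the lemma follows.
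\end{proof}

We measure the size of a solution by
$$\mathcal M(v)=\int_{-3}^{-1}\int_Sv .$$

\begin{lemma}\label{Degree}
There are $M_0,\eps_0>0$, depending only on $n$ and $p$, with the following property. If $\eps\leq\eps_0$, $T\geq2$, and $0<M\leq M_0$, then \eqref{fix} has a solution $(\lambda,v)$ with $\mathcal M(v)=M$.
\end{lemma}

\begin{proof}
Let $\phi=\phi(\theta)\geq0$ be a nonzero, nonincreasing, classical solution of $A\phi=\phi^p$ on $S$. The planar Sobolev inequality on $\{\theta<1\}$, together with monotonicity, gives
$$\norm{\phi}_{L^{p+1}(S)}^2\lesssim\langle A\phi,\phi\rangle=\norm{\phi}_{L^{p+1}(S)}^{p+1}.$$
Hence there is $h_0=h_0(n,p)>0$ such that
\begin{equation}\label{gap}
H_0[\phi]=\Big(\frac12-\frac1{p+1}\Big)\int_S\phi^{p+1}\geq2h_0 .
\end{equation}

We can choose $M_0$ and $\eps_0$ so that every solution with $\eps\leq\eps_0$ and $\mathcal M(v)\leq M_0$ satisfies
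\begin{equation}\label{Hsmall}
0\leq H(t)\leq h_0\qquad(t\leq-3).
\end{equation}
Indeed, otherwise there would be solutions with $\eps_j\to0$, $\mathcal M(v_j)\to0$, and $H_j>h_0$ on $(-3,-1)$. Their limit in Lemma \ref{Limit} vanishes for $-3<t<-1$, so that $H_j\to0$ a.e. in this interval, which is a contradiction.

Now fix $\eps\leq\eps_0$ and $T$. Let $\mathcal F$ be the set of all $v$ with $\mathcal M(v)\leq M_0$ that solve \eqref{fix} for some $\lambda$. By Lemma \ref{Point}, $\mathcal F$ is bounded in $C^{3,1/2}(\{t\leq T\})$. We claim that $v\to0$ as $t\to-\infty$, uniformly for $v\in\mathcal F$.

If not, suitable translates of elements of $\mathcal F$ converge in $C^3_{\rm loc}$ to a nonzero solution $V\in C^{3,1/2}(\RR\times S)$ of $(1-\eps\partial_t)LV=V^p$. Its function $H$ takes values in $[0,h_0]$ by \eqref{Hsmall}, and it satisfies \eqref{Hprime} with $\lambda=0$. Thus $\int_\RR\norm{V_t}_2^2\,dt<\infty$. Consequently, along sequences tending to $\pm\infty$, the translates of $V$ converge in $C^3_{\rm loc}$ to nonnegative nonincreasing solutions $\phi_\pm(\theta)$ of $A\phi=\phi^p$, and $H_0[\phi_\pm]=H(\pm\infty)$. By \eqref{gap}, $\phi_\pm=0$. Then $H\equiv0$, so $V_t\equiv0$ and $V=\phi_+=0$. This contradiction proves the claim.

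Let $C_0$ be the norm of $GK$ on $\mathcal X$. By the claim, there is $t_*<-1$ such that $C_0v^{p-1}\leq1/2$ for $t\leq t_*$ and all $v\in\mathcal F$. Therefore
$$\norm{v}_{\mathcal X}\leq\frac12\norm{v}_{\mathcal X}+C_0e^{-\beta t_*}\sup(v^p+\lambda f).$$
Thus there is $R_1$ such that $\norm{v}_{\mathcal X}<R_1$ for all $v\in\mathcal F$.

Suppose that no solution has $\mathcal M(v)=M$. Then for no $\lambda\geq0$ does $\mathcal T(\lambda,\cdot)$ have a fixed point on the relative boundary of
$$\mathcal U=\{v\in\mathcal C:\ \mathcal M(v)<M,\ \norm{v}_{\mathcal X}<R_1\}.$$
By homotopy invariance, the fixed point index of $\mathcal T(\lambda,\cdot)$ on $\mathcal U$ relative to $\mathcal C$ does not depend on $\lambda$ (see Section 11 of \cite{Am}). It equals $0$, because by Lemma \ref{Point} there are no fixed points for large $\lambda$.

On the other hand, let $v$ be a fixed point for $\lambda=0$. At $t=T$ we have $v=Lv=0$, and so $v_{tt}=-av_t$. Hence
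$$H(T)=-\frac{1+\eps a}{2}\norm{v_t(T)}_2^2\leq0=H(-\infty).$$
By \eqref{Hprime}, $v_t\equiv0$ and thus $v=0$. Since $\norm{\mathcal T(0,v)}_{\mathcal X}=o(\norm{v}_{\mathcal X})$ as $v\to0$, the homotopy $s\mathcal T(0,\cdot)$, $0\leq s\leq1$, shows that this fixed point has index $1$. This is a contradiction.
\end{proof}

We can now pass to the limit.

\begin{proof}[Proof of Theorem \ref{Main}]
Fix $T\geq2$ and $M\in(0,M_0]$. Let $(\lambda_j,v_j)$ be given by Lemma \ref{Degree} for a sequence $\eps_j\to0$. We have
\begin{equation}\label{unit}
\int_t^{t+1}\int_Sv_j^{p+1}\lesssim1\qquad\text{for all } t\in\RR .
\end{equation}
Indeed, on $(-\infty,-4\eps_j]$ we apply Lemma \ref{Energy}, summing $d^{1-2\alpha}$ over dyadic intervals near $0$. On $[-4\eps_j,\infty)$ we use the bound $\int_Sv_j^{p+1}\lesssim\rho(t)^{-2\alpha}$, which follows from \eqref{pt}. Both contributions are bounded because $2\alpha<1$.

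By \eqref{pt}, a subsequence converges to a function $v$ locally uniformly off $\{\theta=0,\ t\leq0\}$. We may assume that the conclusion of Lemma \ref{Limit} holds too. By \eqref{unit} the convergence also takes place in $L^p_{\rm loc}(\RR\times S)$, and so $\mathcal M(v)=M$. By \eqref{mass}, the sources have mass $O(\eps_j^{1-\alpha})$. Hence \eqref{third} gives $Lv=v^p$ in the sense of distributions on $(-\infty,T)\times S$.

Let $R=e^T$ and $u(e^t\omega)=e^{-\alpha t}v(t,\omega)$. From \eqref{pt} and \eqref{refl} we obtain
\begin{equation}\label{ubound}
u(x)\lesssim{\rm dist}(x,\Sigma_1)^{-\alpha},\qquad\text{and}\qquad u(x)\lesssim|x|^{-\frac{n-2}2}\quad\text{for }|x|\geq2 .
\end{equation}
We have $u^{p+1}dx=e^{at}v^{p+1}dt\,d\omega$, $a>0$, and $(p+1)(n-2)>2n$. So \eqref{unit} and \eqref{ubound} give
\begin{equation}\label{total}
\int_{B_R}u^{p+1}dx\lesssim1 .
\end{equation}

The equation $-\Delta u=u^p$ holds in the sense of distributions in $B_R\setminus\{0\}$. It extends across the origin by a cutoff, because $r^{-2}\int_{B_r}u\lesssim r^{n-2-\alpha}\to0$. As $u$ vanishes continuously on $\partial B_R$, it is the Green potential of $u^p$ in $B_R$. It is positive because $M>0$. The Green potentials of $\min\{u^p,k\}$ increase to $u$ as $k\to\infty$, and their Dirichlet integrals do not exceed $\int u^{p+1}$. Hence
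\begin{equation}\label{dir}
u\in H^1_0(B_R),\qquad\int_{B_R}|\nabla u|^2dx\lesssim1 .
\end{equation}
By \eqref{ubound} and elliptic regularity, $u\in C^2(\overline{B_R}\setminus\Sigma_1)$.

The function $R^\alpha u(Rx)$ therefore has all the required properties. Different values of $M$ give different solutions.
\end{proof}

\begin{remark}\label{Five}
The symmetry makes the problem three dimensional near the singular set, and this is why the exponent $5$ appears for every $n$. Step 2 of Lemma \ref{Energy} needs $p$ to be supercritical in the reduced dimension. Step 1 needs $W^{1,\ell}\subset L^2$ on the slices with $\ell$ close to $1$, and this fails when the slices have dimension greater than two.
\end{remark}

\section{Proof of Theorem \ref{Sharp}}

In this section $n=3$, so that $a=1-2\alpha$. Solutions are identified with their superharmonic representatives. We write $u_{x,r}(\xi)=r^\alpha u(x+r\xi)$. A bound $|\mathcal S_u(Y)|\leq\Lambda\sup|Y|$ passes to $u_{x,r}$ with the constant $\Lambda r^{2\alpha}$.

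Let $u\geq0$ be a local solution in $H^1\cap L^{p+1}$. Given a center $x_0$ and a test function $\varphi$ on $\RR$, put
$$V(t,\omega)=e^{\alpha t}u(x_0+e^t\omega),\qquad\psi(x)=|x-x_0|^{-a}\varphi(\log|x-x_0|).$$
If $\psi$ is supported in the domain of $u$, then the field $Y=\psi(x)(x-x_0)$ satisfies
\begin{equation}\label{radial}
\mathcal S_u(Y)=-\int\big(\varphi'H_0[V]+a\varphi\norm{V_t}_2^2\big)dt .
\end{equation}
Indeed, for every smooth $u\geq0$, whether or not it is a solution,
\begin{align*}
\mathcal S_u(Y)&+\alpha\int\big(\nabla u\cdot\nabla(\psi u)-\psi u^{p+1}\big)dx\\
&=\int(-\Delta u-u^p)(Y\cdot\nabla u+\alpha\psi u)\,dx\\
&=\int\varphi\,\langle LV-V^p,V_t\rangle\,dt=\int\varphi\,\big(H_0[V]'-a\norm{V_t}_2^2\big)dt .
\end{align*}
After an integration by parts in $t$, this identity extends to $H^1\cap L^{p+1}$ by mollification. For a solution, the term with the factor $\alpha$ vanishes.

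The next lemma requires no symmetry. Its proof follows the pattern of Pacard's $\eps$-regularity theorem \cite{Pa1}, with stationarity replaced by a bound on $\mathcal S_u$. The counting of scales is that of Cheeger and Naber \cite{CN}.

\begin{lemma}\label{Count}
Let $u\in H^1(B_2)\cap L^{p+1}(B_2)$ be a nonnegative solution of $-\Delta u=u^p$ in $B_2\subset\RR^3$. Suppose that $|\mathcal S_u(Y)|\leq\Lambda\sup|Y|$ for all $Y\in C_c^\infty(B_2;\RR^3)$. Then there is $C=C(p,\Lambda)$ such that, for every $\rho\in(0,1)$, the set $\{x\in B_1:u(x)>C\rho^{-\alpha}\}$ can be covered by at most $C$ balls of radius $\rho$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $\Lambda$. For $x\in B_1$ and $0<r\leq1/4$, let $w=u_{x,r}$, which is a solution in $B_4$, and let $m=m(x,r)=\int_{B_3}w$.

\smallskip
\emph{Step 1.} We show that
\begin{equation}\label{super}
\int_{B_1}\big(|\nabla w|^2+w^{p+1}\big)\lesssim1,\qquad\int_{B_1}w^p\lesssim m^{4/3}+r^{5\alpha/3}.
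\end{equation}
Test functions give $m\lesssim1$, as in Lemma \ref{Point}, and $\int_{B_2}w^p\lesssim m$. The weak Harnack inequality gives $\norm{w}_{L^\ell(B_2)}\lesssim m$.

Let $E(s)=\int_{B_s}w^{p+1}$. We take $Y=\eta(|\xi|)\xi$ in $\mathcal S_w$, test the equation with $\eta(|\xi|)w$, and let $\eta$ tend to the indicator function of $[0,\sigma]$. For a.e. $\sigma\in(1,2)$ we obtain the Pohozaev inequality
$$\Big(\frac12-\frac3{p+1}\Big)E(\sigma)\lesssim r^{2\alpha}+\int_{\partial B_\sigma}\big(|\nabla w|^2+w^2+w^{p+1}\big).$$
Let $1\leq s<s'\leq2$. By H\"older's inequality as in \eqref{holder}, the norm of $w$ in $W^{2,\ell}(B_{(s+s')/2})$ is at most $C(s'-s)^{-2}W$, where
$$W=m+m^{(1-\tau)/\ell}E(s')^{\tau/\ell}.$$
By Fubini's theorem and the Sobolev inequalities on two dimensional spheres, there is a set of $\sigma\in(s,s')$ of positive measure on which
$$\norm{\nabla w}_{L^2(\partial B_\sigma)}+\norm{w}_{L^\infty(\partial B_\sigma)}\lesssim(s'-s)^{-3}W.$$
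Therefore
$$E(s)\lesssim r^{2\alpha}+(s'-s)^{-3(p+1)}(W^2+W^{p+1}).$$
Here $W^2+W^{p+1}\lesssim(1+E(s'))^{1/2}$. Iterating as after \eqref{iter}, we get $E(3/2)\lesssim1$. Caccioppoli's inequality then gives the first bound in \eqref{super}. The choice $s=1$, $s'=3/2$ now yields $E(1)\lesssim r^{2\alpha}+m^{2(1-\tau)/\ell}$. The second bound follows from H\"older's inequality, because $p/(p+1)>5/6$ and $2(1-\tau)/\ell>8/5$.

\smallskip
\emph{Step 2.} We show that there are $m_*,r_*>0$ such that
\begin{equation}\label{epsreg}
u(x)\lesssim r^{-\alpha}\qquad\text{whenever } r\leq r_*\text{ and } m(x,r)\leq m_* .
\end{equation}
In $B_1$, write $w$ as the Green potential of $w^p$ plus a nonnegative harmonic function. For $\kappa\leq1/6$, \eqref{super} gives
$$m(x,\kappa r)\leq C_1\kappa^\alpha m+C_1\kappa^{-3}\big(m^{4/3}+r^{5\alpha/3}\big).$$
We choose $\kappa$, then $m_*$, and then $r_*\leq 1/4$, so that each of
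$$C_1\kappa^\alpha,\qquad C_1\kappa^{-3}m_*^{1/3},\qquad C_1\kappa^{-3}r_*^{5\alpha/3}/m_*$$
is at most $\kappa^{7\alpha/8}/3$. Under the hypotheses in \eqref{epsreg}, induction gives $m(x,\kappa^jr)\leq m_*\kappa^{7\alpha j/8}$ for all $j\geq 0$. By \eqref{super} again,
$$\int_{B_s(x)}u^p\lesssim s^{1-\alpha}(s/r)^{7\alpha/6},\qquad0<s\leq r .$$
The Riesz representation formula now yields
$$u(x)\lesssim r^{-3}\int_{B_r(x)}u+\int_0^r\Big(\int_{B_s(x)}u^p\Big)\frac{ds}{s^2}\lesssim r^{-\alpha}.$$

\smallskip
\emph{Step 3.} We show that there are $J$ and $C_2$ with the following property. For each $x\in B_1$, all but at most $J$ of the integers $j\geq-1$ satisfy
\begin{equation}\label{shell}
u\leq C_22^{j\alpha}\qquad\text{on }\{x'\in B_1:\ 2^{-j-1}<|x'-x|\leq2^{-j}\}.
\end{equation}
Apply \eqref{radial} with center $x$, where $0\leq\varphi\leq 1$ equals $1$ on $[-N,-3]$ and is cut off over unit intervals. The left side is bounded by hypothesis, and $\int|\varphi'H_0[V]|\,dt\lesssim1$ by \eqref{super}. Letting $N\to\infty$, we get
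\begin{equation}\label{defect}
\int_{-\infty}^{-3}\norm{V_t}_2^2\,dt\lesssim1 .
\end{equation}

Let $r=2^{-j}\leq\min\{r_*,e^{-5}\}$ and $I=(\log r-2,\log r+2)$. Suppose that $\int_I\norm{V_t}_2^2\,dt\leq\delta$, and let $\overline V(\omega)$ be the mean of $V(\cdot,\omega)$ over $I$. By \eqref{super}, $\overline V$ is bounded in $H^1(S)$, and hence in $L^{4/\alpha}(S)$. Also $\|V-\overline V\|_{L^2(I\times S)}\lesssim\delta^{1/2}$. For $x'$ as in \eqref{shell} and $\gamma\leq1/12$, H\"older's inequality gives
$$m(x',\gamma r)\lesssim\gamma^\alpha\big(\gamma^{-\alpha/2}+\gamma^{-3/2}\delta^{1/2}\big).$$
We fix $\gamma$, and then $\delta$, so that $m(x',\gamma r)\leq m_*$. Then \eqref{shell} follows from \eqref{epsreg}. By \eqref{defect}, only a bounded number of values of $j$ have been excluded. We call these values exceptional for $x$.

\smallskip
\emph{Step 4.} Let $F_0$ be a finite nonempty subset of $\{x\in B_1:u(x)>C_2\rho^{-\alpha}\}$ whose points are at mutual distances at least $\rho$. If $x\neq x'$ are in $F_0$, then the dyadic shell around $x$ that contains $x'$ is exceptional for $x$.

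As long as $F_i$ has positive diameter $d_i$, split it into at most $N_0$ sets of diameter at most $d_i/8$, where $N_0$ is an absolute constant. Let $F_{i+1}$ be one of these sets with the most points. The process ends with $F_k=\{x\}$, and $F_0$ has at most $N_0^k$ points. For each $i<k$, the set $F_i$ contains a point whose distance from $x$ lies in $[d_i/2,d_i]$. These $k$ points lie in different shells around $x$, so $k\leq J$.

Thus $F_0$ has at most $N_0^J$ points. A maximal such set provides the required covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Sharp}]
Suppose that a finite energy solution lies in $L^{3(p-1)/2}(B)$. Then $-\Delta u=cu$ with $c=u^{p-1}\in L^{3/2}(B)$. By \cite{BK}, an $H^1_0$ solution of such an equation lies in $L^q(B)$ for all $q<\infty$. Hence $u\in C^2(\overline B)$, which contradicts Pohozaev's theorem.

For the converse, let $u$ be the solution in $B_R$ obtained in the proof of Theorem \ref{Main}, and let $v$ be the corresponding function on the cylinder. We pass to the limit in \eqref{Hprime}, using Lemmas \ref{Energy} and \ref{Limit} and Fatou's lemma. It follows that
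$$\nu:=H_0[v]'-a\norm{v_t}_2^2$$
is a nonnegative measure on $(-\infty,0)$, and that
\begin{equation}\label{nu}
\nu((-\infty,t])\lesssim\min\{|t|,1\}^{-2\alpha}.
\end{equation}

Now $\Sigma_1$ is the segment from $-e_1$ to $e_1$, where $e_1=(1,0,0)$. Let $\Pi=\{0,\pm e_1\}$, $x_0\in\Sigma_1\setminus\Pi$, and $d=\frac14{\rm dist}(x_0,\Pi)$. We claim that
\begin{equation}\label{force}
|\mathcal S_u(Y)|\lesssim d^{-2\alpha}\sup|Y|,\qquad Y\in C_c^\infty(B_{2d}(x_0);\RR^3).
\end{equation}
Since $u$ is invariant under $O(1)\times O(2)$, we may replace $Y$ by its average over this group. On the axis $\{z=0\}$, the averaged field coincides with a field $Y_1=|x|^{-a}\varphi(\log|x|)x$. Here $\varphi$ is smooth and supported where $|e^t-|x_0||\leq2d$, and $\sup|\varphi|\lesssim|x_0|^{-2\alpha}\sup|Y|$.

The field $Y_0=Y-Y_1$ vanishes on the axis. As $u$ is smooth off the axis, we have $\mathcal S_u(Y_0)=\mathcal S_u(\chi(|z|/\delta)Y_0)$ for every $\delta>0$. The gradient of the last field is bounded independently of $\delta$ and is supported in $\{|z|\leq\delta\}$. Since $u$ has finite energy, it follows that $\mathcal S_u(Y_0)=0$. By \eqref{radial} with center $0$ and by \eqref{nu},
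$$|\mathcal S_u(Y)|=\Big|\int\varphi\,d\nu\Big|\lesssim|x_0|^{-2\alpha}(1-|x_0|)^{-2\alpha}\sup|Y|.$$
This proves \eqref{force}.

By \eqref{force}, Lemma \ref{Count} applies to $u_{x_0,d}$ with $\Lambda$ depending only on $p$. Letting $\rho\to0$ there, we see that $B_d(x_0)$ contains only finitely many points near which $u$ is unbounded. Hence the singular set of $u$ is a countable compact subset of $\Sigma_1$.

Finally, let $C$ be large and $\rho<1/2$. By \eqref{ubound}, the set $\{u>C\rho^{-\alpha}\}$ lies within distance $\rho$ of $\Sigma_1$. Outside the balls of radius $100\rho$ centered at the points of $\Pi$, it is covered by $O(\log(1/\rho))$ balls $B_d(x_0)$ as above, with $d>\rho$. We apply Lemma \ref{Count} in each of them, with $\rho/d$ in place of $\rho$, and obtain
$$|\{u>C\rho^{-\alpha}\}|\lesssim\rho^3\log(1/\rho).$$
Therefore $u\in L^q(B_R)$ for all $q<3/\alpha=3(p-1)/2$. Rescaling to the unit ball finishes the proof.
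\end{proof}

\section{Proof of Theorem \ref{Entire}}

\begin{proof}[Proof of Theorem \ref{Entire}]
For $R=e^T$, let $u_R$ be the solution in $B_R$ obtained in the proof of Theorem \ref{Main} with $M=M_0$, extended by zero. Recall that $M_0$ and the constants in \eqref{ubound}--\eqref{dir} do not depend on $R$. Thus, along a sequence $R\to\infty$, the functions $u_R$ converge a.e. and in $L^p_{\rm loc}(\RR^n)$ to a distributional solution $u\geq0$ with $u\in L^{p+1}(\RR^n)$ and $\nabla u\in L^2(\RR^n)$. The condition $\mathcal M=M_0$ is preserved, so $u\not\equiv0$. Being superharmonic, $u$ is positive and satisfies $u(x)\geq c|x|^{2-n}$ for $|x|\geq2$, with some $c>0$.

For the upper bound, define $\gamma>0$ by $2+2\gamma=(n-2)(p-1)/2$. By \eqref{ubound}, $u_R^{p-1}\lesssim|x|^{-2-2\gamma}$ for $|x|\geq2$. Hence there is $R_0=R_0(n,p)\geq2$ such that the positive function $\psi=|x|^{2-n}-|x|^{2-n-\gamma}$ satisfies
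$$-\Delta\psi=\gamma(n-2+\gamma)|x|^{-n-\gamma}\geq u_R^{p-1}\psi\qquad\text{for }|x|\geq R_0 .$$
The maximum principle, applied to $u_R/\psi$ in $\{R_0<|x|<R\}$, gives $u_R\lesssim|x|^{2-n}$ there. For $2\leq|x|\leq R_0$ the same bound follows from \eqref{ubound}. We conclude by letting $R\to\infty$.
\end{proof}

\end{document}
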